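\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{discuss}[thm]{Discussion}
\numberwithin{equation}{section}

\newcommand{\ehk}{e_{\rm HK}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Minimal Hilbert-Kunz multiplicity of local rings of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13D40, 13A35; Secondary 13H15, 14B05}

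\begin{abstract}
We prove the Watanabe--Yoshida conjecture in every dimension and every positive characteristic. Among non-regular unmixed local rings of dimension $d$, the ordinary double point has the smallest Hilbert-Kunz function. For $d\ge2$ it is the only singularity of minimal Hilbert-Kunz multiplicity, and the next value is that of the singularity of type $A_2$.

The same method shows that the ordinary double point has the largest F-signature among non-regular local rings.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(A,\frm,k)$ be a Noetherian local ring of characteristic $p>0$ and dimension $d$, and let $q$ run through $p,p^2,\ldots$. Kunz \cite{Ku1} found that $l_A(A/\frm^{[q]})\ge q^d$, with equality exactly for regular rings. The limit
\[
 \ehk(A)=\lim_{q\to\infty}\frac{l_A(A/\frm^{[q]})}{q^d},
\]
which exists by Monsky \cite{Mo}, is the {\it Hilbert-Kunz multiplicity} of $A$. Suppose that $A$ is {\it unmixed}, that is, $\dim\widehat A/\frp=d$ for all associated primes $\frp$ of $\widehat A$. Then $\ehk(A)=1$ only if $A$ is regular \cite{WY1}, and for fixed $p$ and $d$ the other values stay away from $1$ \cite{BE}. In dimension three, Watanabe and Yoshida determined the smallest of them.

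\vspace{2mm}\par\noindent
{\bf Theorem A (\cite[Theorem 3.1]{WY2}).}
A non-regular unmixed local ring $A$ of dimension three has $\ehk(A)\ge\frac43$. When $k=\overline k$ and $p\ne2$, the bound is attained just for $\widehat A\cong k[[X,Y,Z,W]]/(X^2+Y^2+Z^2+W^2)$.

\vspace{2mm}\par
To treat all $d$ and $p$ together, we put $Q_0=0$ and
\[
 Q_N=\begin{cases}
 X_1X_2+\cdots+X_{N-1}X_N&(N\text{ even}),\\
 X_1X_2+\cdots+X_{N-2}X_{N-1}+X_N^2&(N\text{ odd}),
 \end{cases}
 \qquad P_N=Q_{N-1}+X_N^3.
\]
The $d$-dimensional singularities of types $A_1$ and $A_2$ are
\[
 A_{p,d}=\overline{\bbF_p}[[X_1,\ldots,X_{d+1}]]/(Q_{d+1}),\qquad
 B_{p,d}=\overline{\bbF_p}[[X_1,\ldots,X_{d+1}]]/(P_{d+1}).
\]
For odd $p$, the form $Q_{d+1}$ is equivalent to a sum of squares. We call $A$ an {\it ordinary double point} if $\gr_\frm(A)$ is the homogeneous coordinate ring of a smooth quadric in $\mathbb P^d_k$. For $k=\overline k$ this means that $\widehat A\cong k[[X_1,\ldots,X_{d+1}]]/(Q_{d+1})$. Finally, define $c_d$ by $\sec x+\tan x=\sum c_dx^d/d!$.

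\vspace{2mm}\par\noindent
{\bf Conjecture B (\cite[Conjecture 4.2]{WY2}; see \cite[Conjecture 2.4]{JNSWY} for $p=2$).}
Let $A$ be a non-regular unmixed local ring of dimension $d\ge1$.
\begin{enumerate}
\item $\ehk(A)\ge\ehk(A_{p,d})\ge1+c_d/d!$.
\item If $d\ge2$ and $\ehk(A)=\ehk(A_{p,d})$, then $A$ is an ordinary double point.
\end{enumerate}

\vspace{2mm}\par
The restriction $d\ge2$ is needed because $\ehk(A)=e(A)$ in dimension one. The second inequality of (1) concerns quadrics only, and it is known. The number $1+c_d/d!$ is the limit of $\ehk(A_{p,d})$ as $p\to\infty$ \cite{GM}. The inequality is due to Trivedi \cite{Tr} for large $p$ and to Meng \cite{Me1} for all odd $p$; see also \cite{PSSY,Me2}, and \cite{CR} for $p=2$. The rest of the conjecture has been established in the following cases.

\vspace{2mm}\par\noindent
{\bf Theorem C.}
For odd $p$, one has $\ehk(A)\ge\ehk(A_{p,d})$ if $d\le4$ \cite{WY2}, if $d\le6$ or $e(A)\le5$ \cite{AE2}, if $d=7$ \cite{AC}, or if $A$ is a complete intersection \cite{ES}. By Castillo-Rey \cite{CR}, statement (2) holds in these cases as well, and both statements extend to $p=2$ in all of them except $d=7$.

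\vspace{2mm}\par
For arbitrary rings of large dimension, the available bounds were of the size $1+1/(d!\,d^d)$ \cite{AE1,CDHZ}, whereas $c_d/d!$ is asymptotic to $2(2/\pi)^{d+1}$. In this paper we prove Conjecture B in full.

The paper is arranged as follows. Section 1 collects what we need about hypersurfaces. Section 2 contains the key estimate, Theorem \ref{Key}. The idea is to glue two copies of $\Spec A$ along a hypersurface section, and to deform the result into a space with two hypersurface singularities. No deformation of $A$ itself is required. One only needs two nearby regular points of $\Spec A$ whose secant line stays transversal to both tangent spaces. The hypersurfaces are then compared with the quadric by the semicontinuity argument of Enescu and Shimomoto \cite{ES}.

In Section 3 we find such points in a fiber of a generic projection. This gives the conjectured inequality for each $q$, and not only in the limit.

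\vspace{2mm}\par\noindent
{\bf Theorem \ref{Main1}.}
Let $A$ be a non-regular unmixed local ring of dimension $d\ge1$ and characteristic $p>0$, and let $\mathfrak n$ be the maximal ideal of $A_{p,d}$. Then
\[
 l_A(A/\frm^{[q]})\ge l(A_{p,d}/\mathfrak n^{[q]})\quad\text{for every }q.
\]
In particular, $\ehk(A)\ge\ehk(A_{p,d})$.

\vspace{2mm}\par
In Section 4 we settle the case of equality by finding the next value of $\ehk$. For complete intersections the following theorem is the main result of \cite{CR}.

\vspace{2mm}\par\noindent
{\bf Theorem \ref{Main2}.}
Let $A$ be a non-regular unmixed local ring of dimension $d\ge2$ and characteristic $p>0$. If $A$ is an ordinary double point, then $\ehk(A)=\ehk(A_{p,d})$. Otherwise
\[
 \ehk(A)\ge\ehk(B_{p,d})>\ehk(A_{p,d}).
\]

\vspace{2mm}\par
Section 5 gives two further results. One is the conjecture of \cite{WY2} on rings of multiplicity at least three (Corollary \ref{Explicit}). The other proves \cite[Conjecture 2.10]{JNSWY} on the F-signature $s(A)$, together with its case of equality.

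\vspace{2mm}\par\noindent
{\bf Theorem \ref{Main3}.}
Let $A$ be a non-regular F-finite local ring of dimension $d\ge1$ and characteristic $p>0$. Then $s(A)\le s(A_{p,d})=2-\ehk(A_{p,d})$. For $d\ge2$, equality holds if and only if $A$ is an ordinary double point.

\section{Preliminaries}

We write $e=e(A)$ for the multiplicity. The following results of Watanabe and Yoshida are used only in Theorem \ref{Main2} and Corollary \ref{Explicit}. References to \cite{WY2} follow the numbering of the arXiv version.

\begin{fact}[{\cite[Corollaries 1.10, 2.5 and Lemma 3.4]{WY2}}]\label{Small}
Let $A$ be an unmixed local ring of characteristic $p>0$.
\begin{enumerate}
\item If $e=2$ and $\ehk(A)<2$, then $\widehat A$ is a hypersurface.
\item If $d=2$, then $\ehk(A)\ge(e+1)/2$.
\item If $d=3$ and $e\ge3$, then $\ehk(A)\ge13/8$.
\end{enumerate}
\end{fact}

The polar form of a quadratic form $h$ is $\widetilde h(\xi,\xi')=h(\xi+\xi')-h(\xi)-h(\xi')$. Over a field, the {\it radical} of $h$ is the subspace of vectors $\xi$ with $h(\xi)=0$ and $\widetilde h(\xi,-)=0$. We call $h$ {\it degenerate} if its radical is nonzero over the algebraic closure. In $N\ge1$ variables, the degenerate forms are the zeros of a homogeneous polynomial of degree $N$ in the coefficients, namely the discriminant (halved for odd $N$). Over an algebraically closed field, all other forms are equivalent to $Q_N$.

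Let $K$ be a field of characteristic $p$. For $f\in K[[X_1,\ldots,X_N]]$ we denote by $f^{(2)}$ the part of degree two, and we put
\[
 \lambda_q(f)=\dim_KK[[X_1,\ldots,X_N]]/(f,X_1^q,\ldots,X_N^q).
\]
This number is unchanged by field extensions, by changes of coordinates, and by multiplication of $f$ by a unit. The next lemma is essentially in \cite{ES,CR}.

\begin{lemma}\label{Hyp}
Let $f\in(X_1,\ldots,X_N)^2$ and $m\ge1$.
\begin{enumerate}
\item $\lambda_q(f^m)\ge\lambda_q(Q_N^m)$, with equality if $f^{(2)}$ is non-degenerate.
\item If $f^{(2)}$ is degenerate, then $\lambda_q(f^m)\ge\lambda_q(P_N^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $K=\overline K$. Two normal forms, valid in all characteristics, will be used \cite{GK}. If $f^{(2)}$ is non-degenerate, a change of coordinates carries the ideal $(f)$ to $(Q_N)$. If $f^{(2)}$ is a non-degenerate form in $X_1,\ldots,X_{N-1}$ and $X_N^3$ occurs in $f$, a change of coordinates carries $(f)$ to $(P_N)$.

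For any $g$, the number $q^N-\lambda_q((f+cg)^m)$ is the rank of a matrix whose entries are polynomials in $c$. Hence $\lambda_q(f^m)\ge\lambda_q((f+cg)^m)$ for general $c\in K$. For (1) take $g=Q_N$. For (2) choose coordinates in which $f^{(2)}$ does not involve $X_N$, and take $g=P_N$.
\end{proof}

We also need a well-known formula. Let $f\in(X_1,\ldots,X_N)$, let $X,Y$ be two new variables, and put $R=K[[X_1,\ldots,X_N]]/(X_1^q,\ldots,X_N^q)$. The ring $R[X,Y]/(XY+f)$ is $R$-free on $1,X^j,Y^j$ $(j\ge1)$. Modulo $(X^q,Y^q)$, the summands $RX^j$ and $RY^j$ become $R/(f^{q-j})$ for $0\le j<q$, and vanish for $j\ge q$. Thus
\begin{equation}\label{Susp}
 \lambda_q(XY+f)=q^N+2\sum_{m=1}^{q-1}\lambda_q(f^m).
\end{equation}

The strict inequality below is due to Castillo-Rey \cite{CR}. We include a short proof, using the function $\varphi_f$ of Monsky and Teixeira \cite{MT}.

\begin{prop}\label{Strict}
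For $d\ge2$ we have $\ehk(A_{p,d})<\ehk(B_{p,d})\le2$. Moreover, $\ehk(B_{p,3})\le\frac32$.
\end{prop}

\begin{proof}
For a nonzero nonunit $f$ in $N$ variables, put $\varphi_f(m/q)=\lambda_q(f^m)/q^N$. This is well defined since Frobenius is flat. As
\[
 0\le\lambda_q(f^{m+1})-\lambda_q(f^m)\le\lambda_q(f)\le\ord(f)\,q^{N-1},
\]
it extends to a continuous function on $[0,1]$ with $\varphi_f(x)\le\min\{\ord(f)x,1\}$. By (\ref{Susp}),
\[
 \ehk(A_{p,N+1})=2\int_0^1\varphi_{Q_N}(x)\,dx,\qquad
 \ehk(B_{p,N+1})=2\int_0^1\varphi_{P_N}(x)\,dx.
\]
This gives both upper bounds. Since $\varphi_{P_N}\ge\varphi_{Q_N}$ by Lemma \ref{Hyp}, it remains to see that $\varphi_{P_N}\ne\varphi_{Q_N}$ for all $N\ge1$.

For $N=1$ the two functions are $\min\{3x,1\}$ and $\min\{2x,1\}$. For $N=2$ and $5q/6\le m<q$, the ideal $(X_1^q,X_2^q)$ contains $(X_1^2+X_2^3)^m$ but not $(X_1X_2)^m$. If the assertion holds for $N$, then $\ehk(B_{p,N+1})>\ehk(A_{p,N+1})$. So $\varphi_{P_{N+2}}(1/q)>\varphi_{Q_{N+2}}(1/q)$ for large $q$, and it holds for $N+2$.
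\end{proof}

\begin{discuss}\label{Red}
Let $A$ be non-regular and unmixed. We may complete $A$ and enlarge a coefficient field, since this preserves the lengths $l_A(A/\frm^{[q]})$ and extends scalars in $\gr_\frm(A)$. It also preserves unmixedness, because a complete local ring is unmixed if and only if it embeds in a finite free module over a Noether normalization. We have $e\ge2$ by Nagata's theorem \cite[(40.6)]{Na}.

If the resulting ring is not reduced, then $A_\frp$ is not a field for some minimal prime $\frp$. Kunz's localization inequality \cite{Ku2} then gives
\[
 l_A(A/\frm^{[q]})\ge q^d\,l(A_\frp/\frp^{[q]}A_\frp)\ge2q^d\ge\lambda_q(Q_{d+1}).
\]
Theorems \ref{Main1} and \ref{Main2} follow at once in that case. It is therefore enough to consider rings satisfying the following condition.
\begin{itemize}
\item[$(*)$] $A=k[[X_1,\ldots,X_n]]/I$ is reduced and equidimensional, with $d\ge1$ and $e\ge2$. The field $k$ is algebraically closed. The ideal $I$ is generated by series over an infinite subfield $k_0$, and $k$ has infinite transcendence degree over $k_0$.
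\end{itemize}
\end{discuss}

\section{Estimate of the Hilbert-Kunz function by hypersurfaces}

In this section $A$ satisfies $(*)$. Let $V=\kappa[[t]]$, where $\kappa\supseteq k$ is an algebraically closed field, and let $K$ and $v$ be its fraction field and its valuation. A bar denotes reduction modulo $t$. We write $\zeta$ for a list of variables $\zeta_1,\ldots,\zeta_d$.

\begin{defn}\label{Sheets}
Let $r\ge2$. A {\it system of $r$ sheets} on $A$ consists of elements $z_1,\ldots,z_d,w\in\frm$ and $k$-algebra homomorphisms $\theta_1,\ldots,\theta_r:A\to K[[\zeta]]$ subject to the conditions below. Here $\sigma_i(f)$ is the constant term of $\theta_i(f)$, and $w_i=\sigma_i(w)$.
\begin{enumerate}
\item[(S1)] $\sigma_i$ is a local homomorphism $A\to V$, and $A$ is regular at $\ker\sigma_i$.
\item[(S2)] $\theta_i(z_j)=b_j+\zeta_j$, where $b_j\in V$ does not depend on $i$.
\item[(S3)] The $w_i$ are distinct, and for each $f\in A$ there is $\phi\in V[Y]$ such that $\sigma_i(f)=\phi(w_i)$ for all $i$.
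\item[(S4)] The linear part $a_i$ of $\theta_i(w)$ has coefficients in $V$.
\end{enumerate}
We denote the quadratic part of $\theta_i(w)$ by $h_i$.
\end{defn}

Thus the $\sigma_i$ are points in one fiber of the projection $z$. Condition (S3) says that $w$ alone measures their relative position, and (S4) says that the slope of $w$ is bounded on each sheet.

Write $Y^r-1=\prod_{i=1}^r(Y-\omega_i)$ with $\omega_i\in k$; the roots need not be distinct. We call $g\in V[\zeta,Y,W]$ {\it admissible} if
\[
 g\equiv\prod_{i=1}^r\bigl(W-\omega_i(Y-\alpha_i)\bigr)\pmod t
\]
for some $\alpha_1,\ldots,\alpha_r\in V[\zeta]$ without constant term. For such $g$ we put
\[
 g_i=g(\zeta,\theta_i(w),W)\in K[[\zeta,W]].
\]

\begin{thm}\label{Key}
For a system of $r$ sheets on $A$ and an admissible $g$, we have
\[
 r\cdot l_A(A/\frm^{[q]})\ge\sum_{i=1}^r\lambda_q(g_i)\quad\text{for every }q.
\]
\end{thm}

\begin{proof}
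Put $D=K[[\zeta]]/(\zeta_1^q,\ldots,\zeta_d^q)$. Let $L\subseteq D^r$ be the $V$-subalgebra generated by the image of $(\theta_1,\ldots,\theta_r)$. We use the same letter for an element of $A$ and its image in $L$. For $f\in A$ we have
\begin{equation}\label{Frob}
 f^q=(\sigma_1(f)^q,\ldots,\sigma_r(f)^q)\in V^r.
\end{equation}
Since $A$ is finite over its subring $A^q$ of $q$th powers, $L$ is a finite free $V$-module. It contains $\zeta_j=z_j-b_j$. It also contains $w^q$, whose components are distinct elements of $K$. Hence $L[1/t]=D^r$.

Let $f\in\frm$ and choose $\phi$ as in (S3). Then $\phi(0)\in tV$, and $f^q=\phi(w)^q$ in $L$ by (\ref{Frob}). So $\frm^{[q]}\overline L=w^q\overline L$, where $\overline L=L/tL$. As $\overline L$ is a quotient of $A\otimes_k\kappa$, we obtain
\begin{equation}\label{Lbar}
 \dim_\kappa\overline L/w^q\overline L\le l_A(A/\frm^{[q]}).
\end{equation}

Now consider the finite $V$-module
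\[
 M=L[W]/\bigl(g(\zeta,w,W),\,W^q\bigr).
\]
Since $L[1/t]=D^r$, its rank is $\sum_i\lambda_q(g_i)$. Put $x_i=\omega_i(w-\alpha_i)\in\overline L$. We have $\alpha_i^q=0$, so $x_i^q=\omega_i^qw^q$. The ring $M/tM=\overline L[W]/(\prod_i(W-x_i),W^q)$ is filtered by the ideals generated by the partial products of the $W-x_i$. The $i$th factor of this filtration is a quotient of
\[
 \overline L[W]/(W-x_i,W^q)\cong\overline L/w^q\overline L.
\]
Therefore $\rank_VM\le\dim_\kappa M/tM\le r\dim_\kappa\overline L/w^q\overline L$, and (\ref{Lbar}) completes the proof.
\end{proof}

We next produce an admissible $g$ for which every $g_i$ is singular. Choose quadratic forms $u_i\in V[\zeta]$, and put $\alpha_i=a_i+u_i$. By (S4), $\alpha_i\in V[\zeta]$. Define
\begin{equation}\label{Std}
 g=\prod_{i=1}^r\bigl(W-\omega_i(Y-\alpha_i)\bigr)+\prod_{i=1}^r(Y-\alpha_i)-\prod_{i=1}^r(Y-w_i-\alpha_i).
\end{equation}
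This is admissible because $w_i\in tV$. The first product is congruent to $W^r-Y^r$ modulo $(\zeta)$, and its value at $W=0$ cancels the second product. Hence
\begin{equation}\label{Std2}
 g=W^r+\sum_{j=1}^{r-1}\beta_jW^j-\prod_{i=1}^r(Y-w_i-\alpha_i),\qquad\beta_j\in(\zeta)V[\zeta,Y].
\end{equation}
Since $\theta_i(w)-w_i-\alpha_i\in(\zeta)^2$, it follows that $g_i\in(\zeta,W)^2$ for all $i$. When $r=2$, we take $(\omega_1,\omega_2)=(1,-1)$ and put $\delta=w_1-w_2$. Then $\beta_1=\alpha_1-\alpha_2$ and
\begin{equation}\label{Quad}
\begin{aligned}
 g_1^{(2)}&=W^2+(a_1-a_2)W-\delta(h_1-u_1),\\
 g_2^{(2)}&=W^2+(a_1-a_2)W+\delta(h_2-u_2).
\end{aligned}
\end{equation}
Applying Theorem \ref{Key} and Lemma \ref{Hyp}(1) to (\ref{Std}), we get the following.

\begin{cor}\label{KeyCor}
If $A$ has a system of sheets, then $l_A(A/\frm^{[q]})\ge\lambda_q(Q_{d+1})$ for every $q$.
\end{cor}

\section{The lower bound in arbitrary dimension}

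This section is devoted to the first main theorem.

\begin{thm}\label{Main1}
Let $A$ be a non-regular unmixed local ring of dimension $d\ge1$ and characteristic $p>0$. Then $l_A(A/\frm^{[q]})\ge\lambda_q(Q_{d+1})$ for every $q$. In particular, $\ehk(A)\ge\ehk(A_{p,d})$.
\end{thm}

By Discussion \ref{Red} and Corollary \ref{KeyCor}, it is a consequence of the next proposition. Some care is needed in the proof, since a projection may be wildly ramified.

\begin{prop}\label{Exist}
A ring satisfying $(*)$ has a system of two sheets.
\end{prop}

\begin{proof}
Call a tuple $(z,w)=(z_1,\ldots,z_d,w)$ of linear forms in $X_1,\ldots,X_n$ {\it generic} if
\begin{enumerate}
\item[(a)] its $(d+1)n$ coefficients are algebraically independent over $k_0$;
\item[(b)] $(z_1,\ldots,z_d)$ is a reduction of $\frm$;
\item[(c)] $A$ is generically \'etale over $S=k[[z_1,\ldots,z_d]]$.
\end{enumerate}
For a minimal prime $\frp$, the differentials of the field $A_\frp$ form a $d$-dimensional space spanned by the $dX_l$, because $k$ is perfect. Condition (c) asks that the $dz_j$ be a basis. So (b) and (c) hold on a nonempty Zariski open set. The tuples satisfying (a) are Zariski dense, since we may translate one of them by any tuple over $k_0$. Thus generic tuples exist. Moreover, if $(z,w)$ is generic, then so is $(z-sw,w)$ for general $s\in k_0^d$.

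Fix a generic tuple. Then $A$ is a finite torsion-free $S$-module of rank $e$. Let $E$ be the Galois closure over $\Frac S$ of the fields $A_\frp$, and let $\sigma_1,\ldots,\sigma_e:A\to E$ be the $S$-algebra homomorphisms. Extend the order valuation of $S$ to $E$, and embed its valuation ring as a local $k$-subalgebra in some $V=\kappa[[t]]$ with $\kappa$ algebraically closed. The residues $\tau_j$ of $z_j/z_1$ $(2\le j\le d)$ are algebraically independent over $k$. By (b), we have $v(\sigma_i(f))\ge v(z_1)$ for $f\in\frm$. Put $w_i=\sigma_i(w)$.

\begin{description}
\item[Claim 1] For $i\ne j$ we have $v(w_i-w_j)=\min_lv(\sigma_i(X_l)-\sigma_j(X_l))<\infty$.
\end{description}

Let $k_1$ be generated over $k_0$ by the coefficients of $z$. The ring $A$ and its system of parameters $z$ are defined over $k_1$, so the $\sigma_i(X_l)$ are integral over $k_1[[z]]$. The differences $\sigma_i(X_l)-\sigma_j(X_l)$ are not all zero; divide them by one of least value. The residues of the quotients are algebraic over $k_1(\tau_2,\ldots,\tau_d)$, and one of them is $1$. By (a), the coefficients of $w$ are algebraically independent over this field. Hence the corresponding linear combination of the residues is nonzero, which proves Claim 1.

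\vspace{2mm}
In particular, the $w_i$ are distinct and generate $E$ over $\Frac S$. The distinguished polynomial $F=\prod_i(W-w_i)\in S[W]$ generates the kernel of $S[[W]]\to A$, $W\mapsto w$. Let $A'=S[w]\subseteq A$. For a generator $G$ of this kernel, write
\[
 G(z+\eta,w+Y)=\sum_{j\ge1}G_j(\eta,Y),
\]
where $G_j$ is a form of degree $j$ in $\eta_1,\ldots,\eta_d,Y$ with coefficients in $A'$.

\begin{description}
\item[Claim 2] We can choose $(z,w)$ and $G$ so that, for all $i$ and all $j\le e$, the coefficient of $Y^j$ has the least value under $v\circ\sigma_i$ among the coefficients of $G_j$. For $j=e$ this value is $0$.
\end{description}

Start with any generic $(z,w)$ and with $G=F$. The coefficient of $Y^e$ in $G_e$ is then $1$. Keeping $G$, we pass to the coordinates $(z-sw,w)$ for general $s\in k_0^d$. This does not change $A'$.

Whatever $s$ is, the new $v\circ\sigma_i$ is a valuation on $A'/\frp$ for a minimal prime $\frp$ of $A'$. Since the $\tau_j$ are algebraically independent, its center on the blow-up of the maximal ideal is a generic point of the exceptional divisor. By the Krull--Akizuki theorem there are only finitely many such valuations $\nu$ up to equivalence; they are the Rees valuations.

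The change of coordinates preserves the least $\nu$-value of the coefficients of $G_j$, and the new coefficient of $Y^j$ is the old $G_j(s,1)$. As $k_0$ is infinite, $G_j(s,1)$ attains that least value for general $s$, simultaneously for all $\nu$ and all $j\le e$. This proves Claim 2.

\vspace{2mm}
We fix such a choice, and number the $\sigma_i$ so that $\delta=w_1-w_2$ has the largest value among the $w_i-w_j$ $(i\ne j)$. Since $E$ is separable over $\Frac S$, the map $c(z)\mapsto c(z+\zeta)$ on $S$ extends uniquely to a homomorphism
\[
 \theta:E\longrightarrow K[[\zeta]],\qquad\theta(f)\equiv f\pmod{(\zeta)}.
\]
From now on put $\eta=\zeta/\delta$, so that $V[[\eta]]\subseteq K[[\zeta]]$.

\begin{description}
\item[Claim 3] $\theta(w_i)\in w_i+\delta V[[\eta]]$ for $i=1,\ldots,e$.
\end{description}

Consider
\[
 \Phi(\eta,Y)=G(z+\delta\eta,w_i+\delta Y)=\sum_j\delta^j\sigma_i(G_j)\in V[[\eta,Y]].
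\]
The coefficient of $Y^e$ has value $e\,v(\delta)$, and the terms with $j>e$ have larger values. So by Claim 2 the least value of a coefficient of $\Phi$ already occurs in $\Phi(0,Y)$. Since $G$ is a unit times $F$, the series $\Phi(0,Y)$ is a unit of $V[[Y]]$ times
\[
 \gamma\,Y\prod_{l\ne i}\Bigl(1+\frac{\delta}{w_i-w_l}Y\Bigr),\qquad\gamma=\delta\prod_{l\ne i}(w_i-w_l).
\]
Here $\delta/(w_i-w_l)\in V$ by the choice of $\delta$. Hence $\Phi/\gamma$ lies in $V[[\eta,Y]]$, has no constant term, and has a unit as its coefficient of $Y$. The formal implicit function theorem gives $\psi\in(\eta)V[[\eta]]$ with $\Phi(\eta,\psi)=0$. Thus $w_i+\delta\psi$ is a root of $F(z+\zeta,W)=\prod_l(W-\theta(w_l))$. Comparing constant terms, we find that it equals $\theta(w_i)$. This proves Claim 3.

\vspace{2mm}
Now put $\theta_i=\theta\circ\sigma_i$ for $i=1,2$. Condition (S1) holds because $\ker\sigma_i$ is a minimal prime of a reduced ring, and (S2) is clear. By Claim 1, $\delta$ divides $\sigma_1(f)-\sigma_2(f)$ for every $f\in A$, so linear interpolation gives (S3). Claim 3 gives (S4), and it also shows that $\delta h_i$ has coefficients in $V$.
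\end{proof}

\section{The case of equality and the second value}

We now prove the second main theorem.

\begin{thm}\label{Main2}
Let $A$ be a non-regular unmixed local ring of dimension $d\ge2$ and characteristic $p>0$. If $A$ is an ordinary double point, then $\ehk(A)=\ehk(A_{p,d})$. Otherwise $\ehk(A)\ge\ehk(B_{p,d})>\ehk(A_{p,d})$.
\end{thm}

The point is that for $e\ge3$ the hypersurfaces in Theorem \ref{Key} can be made worse than ordinary double points.

\begin{prop}\label{Degen}
Let $A$ satisfy $(*)$, with $d\ge2$ and $e\ge3$. Then there are a system of $r\in\{2,3\}$ sheets and an admissible $g$ such that all $g_i$ lie in $(\zeta,W)^2$ and $g_1^{(2)}$ is degenerate. If $d\ge4$, they can be chosen so that every $g_i^{(2)}$ is degenerate.
\end{prop}

\begin{proof}[Proof of Theorem \ref{Main2}]
The first assertion is contained in Lemma \ref{Hyp}(1), and the strict inequality in Proposition \ref{Strict}. Suppose that $A$ is not an ordinary double point. As $\ehk(B_{p,d})\le2$, we may assume $\ehk(A)<2$ and $(*)$.

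If $e=2$, then $A$ is a hypersurface by Fact \ref{Small}(1), and Lemma \ref{Hyp}(2) applies. Let $e\ge3$. Fact \ref{Small}(2) rules out $d=2$. For $d=3$, Fact \ref{Small}(3) gives $\ehk(A)\ge\frac{13}8>\frac32\ge\ehk(B_{p,3})$. For $d\ge4$, Proposition \ref{Degen}, Theorem \ref{Key} and Lemma \ref{Hyp}(2) give $l_A(A/\frm^{[q]})\ge\lambda_q(P_{d+1})$ for all $q$.
\end{proof}

The proof of Proposition \ref{Degen} occupies the rest of the section. If $u(\zeta,W)$ is a quadratic form with coefficients in $tV$, then replacing $g$ by $g+u$ preserves admissibility and adds $u$ to every $g_i^{(2)}$. We exploit this through the following lemma.

\begin{lemma}\label{Perturb}
Let $f_1,\ldots,f_m$ be quadratic forms on $V^N$ whose reductions have radicals of dimension at least $2m-1$. Then there is a quadratic form $u$ with coefficients in $tV$ such that every $f_i+u$ is degenerate over $K$.
\end{lemma}

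\begin{proof}
Lift the radical of $\overline{f_i}$ to a direct summand $U_i$ of $V^N$. We choose $\xi_i\in U_i$ successively, linearly independent modulo $t$, so that
\[
 \widetilde{f_i}(\xi_j,\xi_i)=\widetilde{f_j}(\xi_j,\xi_i)\qquad(j<i).
\]
This is possible because these $i-1$ linear equations in $\xi_i$ define a direct summand of $U_i$ of rank at least $2m-i\ge i$. Extend $\xi_1,\ldots,\xi_m$ to a basis, with coordinates $Y_1,\ldots,Y_N$. For $i\le m$ and $j\ge i$, let the coefficient of $Y_iY_j$ in $u$ be minus that in $f_i$; it lies in $tV$. Let the other coefficients of $u$ be zero. By the displayed equations, $f_i+u$ does not involve $Y_i$.
\end{proof}

Let $C=\Spec\gr_\frm(A)\subseteq\mathbb A_k^n$ be the tangent cone, and let $C'$ be the union of its $d$-dimensional components, with the reduced structure. Then $\deg C'\le e$, with equality if and only if $C$ is reduced at the generic points of $C'$. We first treat the non-reduced case.

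\begin{lemma}\label{Nonred}
Proposition $\ref{Degen}$ holds if $\deg C'<e$.
\end{lemma}

\begin{proof}
We use the sheets and the notation from the proof of Proposition \ref{Exist}. For each $i\le e$, the residue of $(\sigma_i(X_l)/z_1)_l$ is a $\kappa$-point of $C$ lying over $z=(1,\tau_2,\ldots,\tau_d)$. It lies on $C'$ because the $\tau_j$ are algebraically independent. This fiber of $C'$ is finite by (b), so it has at most $\deg C'$ points. Hence two of the $e$ residues coincide, and $v(\delta)>v(z_1)$.

\begin{description}
\item[Claim] $\theta(f)\in f\cdot(1+tV[[\eta]])$ for every nonzero $f\in E$.
\end{description}

For $f\in S$ this follows from $v(\delta)>v(z_1)$ and $v(f)=\ord(f)\,v(z_1)$. Together with Claim 3 of Section 3, this shows that $\theta(E)\subseteq V[[\eta]][1/t]$. For arbitrary $f\ne0$, write $\theta(f)=t^m\psi$ with $\psi\in V[[\eta]]$ and $\overline\psi\ne0$. Apply $\theta$ to a nontrivial equation $\sum_jy_jf^j=0$ with $y_j\in S$, and divide by an element $y_jt^{mj}$ of least value. By the case of $S$, reduction modulo $t$ gives a nontrivial equation for $\overline\psi$ with coefficients in $\kappa$. So $\overline\psi\in\kappa[[\eta]]$ is a nonzero constant. Since $\theta(f)$ has constant term $f$, the claim follows.

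\vspace{2mm}
Let $\partial_j$ be the extension of $\partial/\partial z_j$ to $E$. Then $\theta(\partial_jf)=\partial\theta(f)/\partial\zeta_j$, since both sides are derivations and they agree on $S$. The coefficient of $\eta_j$ in the claim gives
\[
 \delta\,\partial_jf\in f\cdot tV\qquad(f\in E).
\]
Taking $f=\delta$, we see that $a_1-a_2=\sum_j(\partial_j\delta)\zeta_j$ vanishes modulo $t$. Taking $f=\partial_lw_i\in V$, we see that the matrix $(\delta\,\partial_j\partial_lw_i)$ of the polar form of $\delta h_i$ vanishes modulo $t$. Hence $\overline{\delta h_i}$ is zero if $p>2$, and is the square of a linear form in $\zeta$ if $p=2$.

Let $g$ be given by (\ref{Std}) with $u_1=u_2=0$. By (\ref{Quad}), the reduction of each $g_i^{(2)}$ is the square of a linear form in $d+1$ variables, so its radical has dimension $d$. We conclude by Lemma \ref{Perturb}, with $m=2$ if $d\ge3$ and $m=1$ if $d=2$.
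\end{proof}

From now on assume $\deg C'=e$. Call $\bp\in C'(k)$ {\it simple} if $C$ is smooth at $\bp$. Simple points are nonzero and form a dense open subset of $C'$. We regard the tangent space $T_\bp$ as a linear subspace of $k^n$; it contains $\bp$.

\begin{lemma}\label{Lift}
Let $r\in\{2,3\}$, and let $\bp_1,\ldots,\bp_r$ be distinct simple points on an affine line. Let $z_1,\ldots,z_d$ be linear forms which are constant on the line and give coordinates on each $T_{\bp_i}$. Let $w$ be a linear form which is not constant on the line. Then $z,w$ belong to a system of $r$ sheets over $V=k[[t]]$ with the following properties.
\begin{enumerate}
\item $w_i\equiv t\,w(\bp_i)\pmod{t^2}$, and $th_i$ has coefficients in $V$.
\item $\overline{a_i}$ and $\overline{th_i}$ are the linear and quadratic parts of $w|_C$ at $\bp_i$, in the local coordinates $z_j-z_j(\bp_i)$.
\end{enumerate}
\end{lemma}

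\begin{proof}
Consider the extended Rees algebra $\mathcal R=A[t,\frm/t]\subseteq A[t,t^{-1}]$. Since $\mathcal R/t\mathcal R=\gr_\frm(A)$, it is regular at $\bp_i$, and its completion there is $k[[t,\eta]]$ with $\eta_j=z_j/t-z_j(\bp_i)$. Let $\theta_i$ be the composite of $A\to k[[t,\eta]]$ with the substitution $\eta=\zeta/t$. The image of $w$ in $k[[t,\eta]]$ is $t$ times a lifting of the expansion of $w|_C$. This gives (1), (2) and (S4), and (S2) is clear.

The localization of $\mathcal R_{\bp_i}$ at the prime $(\eta)$ is regular. It is a localization of $A[t,t^{-1}]$, hence faithfully flat over $A_{\ker\sigma_i}$. This proves (S1).

The image of $V[Y]$ in $V^r$ under $Y\mapsto(w_i)_i$ is a closed subring. So it suffices to check (S3) for linear forms $y$ which are constant on the line. For these, $\sigma_i(y)\equiv t\,y(\bp_1)\pmod{t^2}$. As $v(w_i-w_j)=1$ and $r\le3$, the Lagrange interpolation polynomial has coefficients in $V$.
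\end{proof}

We distinguish two cases according to the linear span $\langle C'\rangle$. Its dimension exceeds $d$, since $\deg C'>1$.

\begin{lemma}\label{Three}
Proposition $\ref{Degen}$ holds if $\deg C'=e$ and $\dim\langle C'\rangle=d+1$.
\end{lemma}

\begin{proof}
Here $C'$ is a reduced hypersurface of degree $e\ge3$ in its span. A general line in the span meets it transversally in $e$ simple points. Apply Lemma \ref{Lift} to three of them, and let $g$ be given by (\ref{Std}) with all $u_i=0$.

We read off $g_i^{(2)}$ from (\ref{Std2}). The terms $W^3$ and $\beta_2W^2$ contribute nothing. Since $\beta_1$ is a quadratic form in $\zeta,Y$ without a term $Y^2$, the contribution of $\beta_1W$ is divisible by $w_i$. The last term contributes $-h_i\prod_{j\ne i}(w_i-w_j)$, which is divisible by $t$ by Lemma \ref{Lift}(1). So $g_i^{(2)}$ reduces to the zero form in $d+1$ variables. We conclude by Lemma \ref{Perturb}, with $m=3$ if $d\ge4$ and $m=1$ otherwise.
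\end{proof}

\begin{lemma}\label{Codim2}
Proposition $\ref{Degen}$ holds if $\deg C'=e$ and $\dim\langle C'\rangle\ge d+2$.
\end{lemma}

\begin{proof}
Let $\bp$ be simple and let $x$ be a linear form vanishing on $T_\bp$. Then $x|_C$ vanishes to order at least two at $\bp$. Its quadratic part is a form $\II_{\bp,x}$ on $T_\bp$, which depends linearly on $x$. The vector $\bp$ lies in its radical: if $y$ is linear with $y(\bp)=1$, then $x=y\cdot(x/y)$, and $x/y$ comes from the projectivized cone. Call $(\bp,x)$ {\it parabolic} if the induced form on $T_\bp/k\bp$ is degenerate.

\begin{description}
\item[Claim] There are parabolic pairs $(\bp_1,x_1)$ and $(\bp_2,x_2)$ such that $x_1(\bp_2)=x_2(\bp_1)=1$.
\end{description}

By scaling, it is enough to make the two values nonzero. Suppose first that some component $C_0$ of $C'$ has $\dim\langle C_0\rangle\ge d+2$. At each simple point $\bp\in C_0$, the linear forms on $\langle C_0\rangle$ which vanish on $T_\bp$ form a space of dimension at least two. Since $d-1\ge1$, the discriminant has a nonzero root in this space. Consider the parabolic pairs $(\bp,x)$ with $\bp\in C_0$ and $x$ a nonzero form on $\langle C_0\rangle$. They form a locally closed set, and we have just seen that some irreducible component $\Sigma$ of it dominates $C_0$. No such $x$ vanishes on all of $C_0$, so neither $x_1(\bp_2)$ nor $x_2(\bp_1)$ vanishes identically on $\Sigma\times\Sigma$. A general point of $\Sigma\times\Sigma$ will do.

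Otherwise every component spans a space of dimension at most $d+1$. These spans cannot form a chain, so there are components $C_1,C_2$ with incomparable spans. Choose $x_1$ vanishing on $C_1$ but not on $C_2$, choose $x_2$ in the opposite way, and take general points $\bp_i\in C_i$. Then $\II_{\bp_i,x_i}=0$, and the claim is proved.

\vspace{2mm}
The vector $\bp_2-\bp_1$ lies in neither $T_{\bp_1}$ nor $T_{\bp_2}$. The form $z_1=x_1+x_2$ has the value $1$ at both points. So we can apply Lemma \ref{Lift} with $w=x_1$, with this $z_1$, and with general $z_2,\ldots,z_d$ vanishing on $\bp_2-\bp_1$. Using $w=x_1$ at $\bp_1$ and $w=z_1-x_2$ at $\bp_2$, we find
\[
 \delta\equiv-t\pmod{t^2},\qquad\overline{a_1-a_2}=-\zeta_1,\qquad\overline{\delta h_i}=(-1)^i\,\II_{\bp_i,x_i}.
\]
The radical of $\II_{\bp_i,x_i}$ has dimension at least two, so it contains a nonzero vector on which $\zeta_1$ vanishes. Lift this vector to $\xi_i\in V^d$ with $(a_1-a_2)(\xi_i)=0$, and take a basis of $V^d$ beginning with $\xi_i$. The terms of $\delta h_i$ which involve the first coordinate are divisible by $t$, hence by $\delta$. Write their sum as $\delta u_i$. Then $u_i\in V[\zeta]$, and $\xi_i$ lies in the radical of $h_i-u_i$. Define $g$ by (\ref{Std}) with these $u_i$. By (\ref{Quad}), the vector $(\xi_i,0)$ lies in the radical of $g_i^{(2)}$ for $i=1,2$.
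\end{proof}

Lemmas \ref{Nonred}, \ref{Three} and \ref{Codim2} cover all cases, so Proposition \ref{Degen} is proved.

\section{An explicit bound and the F-signature}

Conjecture 4.4 of \cite{WY2} predicts a gap of $1/d!$ above $1+c_d/d!$ for rings with $e\ge3$. The arXiv version prints the bound without the summand $1$; the cases $d\le4$ treated there show that the form below is intended.

\begin{cor}\label{Explicit}
Let $A$ be an unmixed local ring of dimension $d\ge1$ and characteristic $p>0$.
\begin{enumerate}
\item If $d\ge2$ and $A$ is neither regular nor an ordinary double point, then
\[
 \ehk(A)\ge1+\frac{3\sqrt3}{8}\Bigl(\frac2\pi\Bigr)^{d-2}.
\]
\item If $e(A)\ge3$, then $\ehk(A)\ge1+(c_d+1)/d!$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By Theorem \ref{Main2} we may take $A=B_{p,d}$. Give $X_{d-1}$ the degree $\frac13$ and $X_1,\ldots,X_{d-2}$ the degree $\frac12$, so that $f=P_{d-1}$ has degree $1$. As a graded $k[f]$-module, $R=k[X_1,\ldots,X_{d-1}]/(X_1^q,\ldots,X_{d-1}^q)$ is a direct sum of cyclic modules, of lengths $n_j\le q$. Then $\lambda_q(f^m)=\sum_j\min\{m,n_j\}$, and (\ref{Susp}) becomes
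\[
 \lambda_q(P_{d+1})=q^d+\sum_jn_j(q-n_j).
\]
We estimate $\chi=\sum_\nu(\dim_kR_\nu)\exp(2\pi\sqrt{-1}\,\nu/q)$ in two ways. It is a product over the variables, and a variable of degree $\nu$ contributes a factor of modulus $\sin(\pi\nu)/\sin(\pi\nu/q)\ge q\sin(\pi\nu)/(\pi\nu)$. It is also a sum over the cyclic summands. Since $\sin\pi x\le4x(1-x)$ on $[0,1]$, we get
\[
 q^{d-1}\,\frac{3\sqrt3}{2\pi}\Bigl(\frac2\pi\Bigr)^{d-2}\le|\chi|\le\sum_j\frac{\sin(\pi n_j/q)}{\sin(\pi/q)}\le\frac{4\sum_jn_j(q-n_j)}{q^2\sin(\pi/q)}.
\]
Letting $q\to\infty$ proves (1).

(2) For $d=1$ we have $\ehk(A)=e\ge3$, and for $d=2,3$ the assertion follows from Fact \ref{Small}. Let $d\ge4$ and put $\varepsilon=(2/\pi)^{d+1}$. By (1), $\ehk(A)>1+2.5\,\varepsilon$. On the other hand $1/d!<0.4\,\varepsilon$, and Euler's formula gives
\[
 \frac{c_d}{d!}=2\varepsilon\sum_{j\in\mathbb Z}(4j+1)^{-d-1}<2.02\,\varepsilon.\qedhere
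\]
\end{proof}

We turn to the F-signature. If $A$ is reduced and F-finite with perfect residue field, let $\frk_q(A)$ be the largest rank of a free summand of the $A^q$-module $A$. Then $s(A)=\lim\frk_q(A)/q^d$ \cite{HL,Tu}. We use the following known facts.
\begin{itemize}
\item If $s(A)>0$, then $A$ is strongly F-regular, hence reduced and Cohen--Macaulay \cite{AL}.
\item $s(A)$ is unchanged by completion and by extension of a coefficient field \cite{Ya}.
\item A hypersurface $f$ in $d+1$ variables has $\frk_q=q^{d+1}-\lambda_q(f^{q-1})$. This follows from Fedder's description of the Frobenius splittings \cite{Fe}.
\item A hypersurface of multiplicity two has $s=2-\ehk$ \cite[Example 2.3]{WY3}.
\end{itemize}

\begin{thm}\label{Main3}
Let $A$ be a non-regular F-finite local ring of dimension $d\ge1$ and characteristic $p>0$. Then $s(A)\le s(A_{p,d})=2-\ehk(A_{p,d})$. For $d\ge2$, equality holds if and only if $A$ is an ordinary double point.
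\end{thm}

The proof rests on a counterpart of Theorem \ref{Key}.

\begin{prop}\label{KeyF}
In the situation of Theorem $\ref{Key}$,
\[
 r\cdot\frk_q(A)\le\sum_{i=1}^r\bigl(q^{d+1}-\lambda_q(g_i^{q-1})\bigr).
\]
\end{prop}

\begin{proof}
We keep the notation of the proof of Theorem \ref{Key}, and write $\rank(y\mid H)$ for the $\kappa$-rank of multiplication by $y$ on $H$.

Let $\Gamma\subseteq V^r$ be the $V$-algebra generated by the image of $A^q$. By (\ref{Frob}) and (S3), $\Gamma=V[w^q]\cong V[Y]/(\prod_i(Y-w_i^q))$. Hence $\overline\Gamma\cong\kappa[Y]/(Y^r)$, with $Y$ corresponding to $w^q$. By (S1) and Kunz's theorem, $A$ is locally free of rank $q^d$ over $A^q$ at each $\ker\sigma_i$. So the surjection $A\otimes_{A^q}\Gamma\to L$ is between $V$-modules of the same rank $rq^d$, and its kernel is the $V$-torsion. It follows that the $\Gamma$-module $L$ has a free summand of rank $\frk_q(A)$. Thus
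\[
 \frk_q(A)\le\rank\bigl(w^{(r-1)q}\mid\overline L\bigr).
\]

Put $\overline g=\prod_i(W-x_i)\in\overline L[W]$. The module $\overline L[W]/(\overline g)$ has a filtration with $r$ factors isomorphic to $\overline L$, and $W$ acts on the $i$th of them as $x_i$. Since $x_i^q=\omega_i^qw^q$, we get
\[
 r\cdot\rank\bigl(w^{(r-1)q}\mid\overline L\bigr)\le\rank\bigl(W^{(r-1)q}\mid\overline L[W]/(\overline g)\bigr).
\]

Next, $\overline g^{\,q}=W^{rq}-w^{rq}=W^{rq}$. If $y\in\overline L[W]$ satisfies $\overline g^{\,q-1}y\in(W^q)$, then multiplying by $\overline g$ and cancelling $W^q$ gives $W^{(r-1)q}y\in(\overline g)$. Therefore
\[
 \rank\bigl(W^{(r-1)q}\mid\overline L[W]/(\overline g)\bigr)\le\rank\bigl(\overline g^{\,q-1}\mid\overline L[W]/(W^q)\bigr).
\]
Finally, $L[W]/(W^q)$ is free over $V$. So the last rank is at most the $K$-rank of $g^{q-1}$ on $D^r[W]/(W^q)$, which is the right-hand side of the proposition.
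\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
By Proposition \ref{Strict}, $s(A_{p,d})>s(B_{p,d})\ge0$ for $d\ge2$. So we may assume that $s(A)>0$, and then that $A$ is Cohen--Macaulay and satisfies $(*)$. Apply Proposition \ref{KeyF} to the sheets of Proposition \ref{Exist} and the polynomial (\ref{Std}). Lemma \ref{Hyp}(1) with $m=q-1$ gives $\frk_q(A)\le\frk_q(A_{p,d})$, and hence the inequality. The same lemma shows that an ordinary double point attains equality.

Suppose that $d\ge2$ and that $A$ is not an ordinary double point. If $e=2$, then $A$ is a hypersurface, and $s(A)\le s(B_{p,d})$ by Lemma \ref{Hyp}(2). If $e\ge3$, then Propositions \ref{Degen} and \ref{KeyF}, together with Lemma \ref{Hyp}, give
\[
 s(A)\le\frac1r\,s(B_{p,d})+\frac{r-1}r\,s(A_{p,d}).
\]
In both cases $s(A)<s(A_{p,d})$.
\end{proof}

\begin{thebibliography}{JNSWY}

\bibitem[AC]{AC} I. M. Aberbach and N. Cox-Steib, {\it Bounds for the Hilbert-Kunz multiplicity of singular rings}, arXiv:2402.05822.

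\bibitem[AE1]{AE1} I. M. Aberbach and F. Enescu, {\it Lower bounds for Hilbert-Kunz multiplicities in local rings of fixed dimension}, Michigan Math. J. {\bf 57} (2008), 1--16.

\bibitem[AE2]{AE2} I. M. Aberbach and F. Enescu, {\it New estimates of Hilbert-Kunz multiplicities for local rings of fixed dimension}, Nagoya Math. J. {\bf 212} (2013), 59--85.

\bibitem[AL]{AL} I. M. Aberbach and G. J. Leuschke, {\it The F-signature and strong F-regularity}, Math. Res. Lett. {\bf 10} (2003), 51--56.

\bibitem[BE]{BE} M. Blickle and F. Enescu, {\it On rings with small Hilbert-Kunz multiplicity}, Proc. Amer. Math. Soc. {\bf 132} (2004), 2505--2509.

\bibitem[CR]{CR} J. Castillo-Rey, {\it Strong Watanabe--Yoshida conjecture for complete intersections}, arXiv:2506.09019.

\bibitem[CDHZ]{CDHZ} O. Celikbas, H. Dao, C. Huneke and Y. Zhang, {\it Bounds on the Hilbert-Kunz multiplicity}, Nagoya Math. J. {\bf 205} (2012), 149--165.

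\bibitem[ES]{ES} F. Enescu and K. Shimomoto, {\it On the upper semi-continuity of the Hilbert-Kunz multiplicity}, J. Algebra {\bf 285} (2005), 222--237.

\bibitem[Fe]{Fe} R. Fedder, {\it F-purity and rational singularity}, Trans. Amer. Math. Soc. {\bf 278} (1983), 461--480.

\bibitem[GM]{GM} I. M. Gessel and P. Monsky, {\it The limit as $p\to\infty$ of the Hilbert-Kunz multiplicity of $\sum x_i^{d_i}$}, arXiv:1007.2004.

\bibitem[GK]{GK} G.-M. Greuel and H. Kr\"oning, {\it Simple singularities in positive characteristic}, Math. Z. {\bf 203} (1990), 339--354.

\bibitem[HL]{HL} C. Huneke and G. J. Leuschke, {\it Two theorems about maximal Cohen--Macaulay modules}, Math. Ann. {\bf 324} (2002), 391--404.

\bibitem[JNSWY]{JNSWY} J. Jeffries, Y. Nakajima, I. Smirnov, K.-i. Watanabe and K.-i. Yoshida, {\it Lower bounds on Hilbert--Kunz multiplicities and maximal F-signatures}, arXiv:2002.06166.

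\bibitem[Ku1]{Ku1} E. Kunz, {\it Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. {\bf 91} (1969), 772--784.

\bibitem[Ku2]{Ku2} E. Kunz, {\it On Noetherian rings of characteristic $p$}, Amer. J. Math. {\bf 98} (1976), 999--1013.

\bibitem[Me1]{Me1} C. Meng, {\it Analysis in Hilbert-Kunz theory}, preprint, 2025.

\bibitem[Me2]{Me2} C. Meng, {\it Hilbert-Kunz multiplicity of quadrics decreases}, arXiv:2606.04346.

\bibitem[Mo]{Mo} P. Monsky, {\it The Hilbert-Kunz function}, Math. Ann. {\bf 263} (1983), 43--49.

\bibitem[MT]{MT} P. Monsky and P. Teixeira, {\it $p$-Fractals and power series I}, J. Algebra {\bf 280} (2004), 505--536.

\bibitem[Na]{Na} M. Nagata, {\it Local Rings}, Interscience, New York, 1962.

\bibitem[PSSY]{PSSY} I. Pak, B. Shapiro, I. Smirnov and K.-i. Yoshida, {\it Hilbert-Kunz multiplicity of quadrics via Ehrhart theory}, arXiv:2508.17915.

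\bibitem[Tr]{Tr} V. Trivedi, {\it The Hilbert-Kunz density functions of quadric hypersurfaces}, arXiv:2109.11784.

\bibitem[Tu]{Tu} K. Tucker, {\it F-signature exists}, Invent. Math. {\bf 190} (2012), 743--765.

\bibitem[WY1]{WY1} K.-i. Watanabe and K.-i. Yoshida, {\it Hilbert-Kunz multiplicity and an inequality between multiplicity and colength}, J. Algebra {\bf 230} (2000), 295--317.

\bibitem[WY2]{WY2} K.-i. Watanabe and K.-i. Yoshida, {\it Hilbert-Kunz multiplicity of three-dimensional local rings}, Nagoya Math. J. {\bf 177} (2005), 47--75; arXiv:math/0307294.

\bibitem[WY3]{WY3} K.-i. Watanabe and K.-i. Yoshida, {\it Minimal relative Hilbert-Kunz multiplicity}, Illinois J. Math. {\bf 48} (2004), 273--294.

\bibitem[Ya]{Ya} Y. Yao, {\it Observations on the F-signature of local rings of characteristic $p$}, J. Algebra {\bf 299} (2006), 198--218.

\end{thebibliography}

\end{document}
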